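\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{definition*}{Definition}
\newcommand{\GG}{\mathbf G}\newcommand{\HH}{\mathbf H}
\newcommand{\g}{\mathfrak g}\newcommand{\hh}{\mathfrak h}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\LL}{\mathcal L(\Pi,\Sigma)}
\newcommand{\eps}{\varepsilon}\newcommand{\st}{\mathrm{stab}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
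\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Averages of Gan--Gross--Prasad periods]{A short proof of the Nelson--Venkatesh theorem on averages of Gan--Gross--Prasad periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nelson and Venkatesh evaluated averages of Gan--Gross--Prasad periods in every rank, with the form on the larger group fixed. We give a short proof of their theorem.

Their microlocal calculus is replaced by elementary properties of rescaled test functions. Their analysis of relative characters is replaced by an integration by parts that expresses the conjugation invariance of a character. The Kirillov formula and Ratner's theorem remain the main external inputs.

We also correct the statement in one case, that of certain dihedral forms on $\SO_3$.
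\end{abstract}
\maketitle

\section{Introduction}

Few moments of $L$-functions of large degree are understood asymptotically. A notable exception is the theorem of Nelson and Venkatesh \cite[Theorem 31.11]{NV}. Its proof rests on a microlocal calculus for Lie group representations, developed down to the Planck scale, and fills most of a paper of two hundred pages.

This note proves the theorem without that calculus, and without using any result of \cite{NV}.

\subsection{The result}
Let $(\GG,\HH)$ be an anisotropic form of $(\SO_{n+1},\SO_n)$, $n\ge2$, or of $(\mathrm U_{n+1},\mathrm U_n)$, $n\ge1$, over a number field. Fix an automorphic representation $\Pi$ of $\GG$ and an archimedean place $\mathfrak q$. For an automorphic representation $\Sigma$ of $\HH$, let $\LL$ be the ratio of the squared period to the local matrix coefficient integrals. The conjectures of Ichino--Ikeda and N.~Harris \cite{II,Har} express it as a central $L$-value.

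Let $\cF_h$ be the family of locally distinguished $\Sigma$ whose infinitesimal character at $\mathfrak q$ lies in $h^{-1}U$, for a fixed region $U$, and which satisfy fixed conditions elsewhere. The definitions and local assumptions are those of \cite{NV}. They are recalled in \S\ref{s:setting}, and the precise statement is Theorem~\ref{t:main}.

\begin{Theorem*}
If $\HH$ is a form of $\SO_2$, assume that $\Pi$ is not dihedral with respect to the splitting field of $\HH$. Then
\[
\lim_{h\to0}\frac1{|\cF_h|}\sum_{\Sigma\in\cF_h}\LL=\frac12 .
\]
\end{Theorem*}

The proviso about $\SO_2$ is absent from \cite{NV}, but it is necessary. In \S\ref{s:dihedral} we compute the limit in the excluded case too, and show that it can be $0$. The discrepancy comes from \cite[\S27.2]{NV}, where the spinor norm is taken to be surjective on $\SO_2$.

\subsection{Plan of the proof}
Let $\pi,\sigma$ be the components of $\Pi,\Sigma$ at $\mathfrak q$, and $G,H$ the local groups there. For a positive operator $T=\sum v_i\otimes\overline{v_i}$ on $\pi$, Parseval's identity reads, if we suppress the other places,
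\[
\sum_i\int_{[\HH]}|v_i|^2=\sum_\Sigma\LL\,\cH_\sigma(T).
\]
Here $\cH_\sigma(T)$ is the integral of $\tr(\pi(s^{-1})T)$ against the character of $\sigma$. As in \cite{NV}, we take for $T$ convolution by a function living at scale $h$, and evaluate the left side by Ratner's theorem. Three changes shorten the treatment of the right side.

\begin{enumerate}[(i)]
\item \emph{Integration by parts.} The main local problem is to show that $\tr(\pi(s)T)$ is negligible unless $s\in H$ is within about $h$ of the identity. For $X\in\g$,
\begin{equation}\label{e:ibp}
\tr\bigl(\pi(s)\pi(Y)T\bigr)=\tr\bigl(\pi(s)[\pi(X),T]\bigr),
\qquad Y=X-\Ad(s^{-1})X .
\end{equation}
For suitable $X$, multiplication by $\pi(Y)$ magnifies $T$ by $1/h$, while the commutator does not. Iterating gives the decay, for small and large $s$ at once (\S\ref{s:rel}). Nothing has to be localized at a finer scale.
\item \emph{One weight for two sums.} We obtain $\cH_\sigma(T)$ as an integral over the coadjoint orbit of $\sigma$. The trace formula counts the family with the same weight (\S\ref{s:weighted}), so no volume forms need to be compared.
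\item \emph{Truncation by moments.} Unwanted $\Sigma$ are removed from both sums by a single lemma on positive definite functions (\S\ref{s:trunc}).
\end{enumerate}

\subsection{Relation to earlier work}
The overall plan is that of \cite{NV}, which builds on Bernstein--Reznikov \cite{BR} among others. From \cite{NV} we also take the limit measures of \S\ref{s:equi}, the two reasons why a representation can be discarded in \S\ref{s:trunc}, and the idea of Lemma~\ref{l:cusp}. The use of cyclic vectors in \S\ref{s:stab} follows \cite{RS} and \cite[\S14]{NV}. Our test functions are a variant of Schwartz functions on Connes's tangent groupoid \cite{CR}; see also \cite{Ri}. Identity \eqref{e:ibp} is a form of the familiar principle that a trace is concentrated at fixed points, as in \cite{DG}.

We know of no other proof of the theorem. Nelson \cite{Ne} refines the calculus and uses the relative character asymptotics of \cite{NV}. Assing--Toma \cite{AT} explain the method for $\mathrm{GL}_2$, and Hammonds \cite{Ham} treats a non-stable $p$-adic case. Wen \cite{We} studies a different aspect, in which non-tempered terms are also removed by weak convergence of spectral measures.

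We do not recover the complete local asymptotic expansions of \cite{NV}, or their uniformity in $\pi$. The theorem needs neither.

\subsection{Conventions}
Limits are taken as $h\to0^+$, and $O(h^\infty)$ means $O(h^N)$ for every $N$. The trace norm is $\|\cdot\|_1$. Complex groups are regarded as real groups. A Haar measure $dg$ determines $dx$ on the Lie algebra by $dg=j(x)\,dx$ for $g=e^x$, with $j(0)=1$. We put $\hat u(\xi)=\int u(x)e^{i\langle x,\xi\rangle}dx$, and write $\check a$ for the inverse transform and $d\xi$ for the dual measure.

\part{Rescaled test functions}

\section{Background on orbits and characters}\label{s:back}

Let $G$ be the group of real points of a connected reductive group. Let $2d_G$ be the dimension of a regular coadjoint orbit, and $\omega$ the normalized symplectic measure on a union of such orbits. The invariant polynomials define a map $\xi\mapsto[\xi]$ from $\g^*$ to a real affine space $[\g^*]$, to which dilations descend.

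An irreducible unitary representation $\rho$ has an infinitesimal character $\lambda_\rho\in[\g^*]$. Thus each homogeneous invariant $p$ is the principal symbol of a central element $z_p$ of the enveloping algebra that acts on $\rho$ by $p(\lambda_\rho)$. Here $X\in\g$ has symbol $i\langle X,\xi\rangle$.

We use the following classical results.

\begin{enumerate}[(A)]
\item (Kostant \cite{Ko1,Ko2}.) On the regular set, $\xi\mapsto[\xi]$ is a submersion, and each fibre consists of boundedly many orbits, all open in it. The centralizer in $[\g,\g]$ of a regular nilpotent element is abelian and consists of nilpotent elements.

\item (Harish-Chandra; see \cite[Part I]{Va}.) A regular orbit meets the ball $|\xi|\le t$ in a set of measure $O(t^{d_G})$, uniformly in the orbit. For $t=1$ and semisimple orbits, this is the boundedness of the invariant integral. The general case follows from (A), Fatou's lemma and homogeneity.

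\item (Rossmann \cite{Ro1,Ro2,Ro3}.) For irreducible tempered $\rho$ there is a finite union $\cO_\rho$ of regular orbits over $\lambda_\rho$ with the following property. On a fixed neighbourhood of $0$, the character of $\rho$ at $e^x$ equals $j(x)^{-1/2}\int_{\cO_\rho}e^{i\langle x,\xi\rangle}d\omega$, as a distribution.

\item (\cite{BV,Ro2,Ro3,Ko3}.) For fixed irreducible tempered $\pi$, the symplectic measure of $h\cO_\pi$ converges weakly to that of a union $\cO$ of regular nilpotent orbits, the \emph{limit orbit}. It is nonempty when $\pi$ is generic. By (B), the convergence holds against Schwartz functions.

\item (Cowling--Haagerup--Howe \cite{CHH}.) Let $K$ be a maximal compact subgroup and $\Xi_G$ the Harish-Chandra function. For $K$-finite unit vectors $v,w$ in a tempered representation $\rho$,
\[
|\langle\rho(g)v,w\rangle|\le\Xi_G(g)\,(\dim\langle Kv\rangle\dim\langle Kw\rangle)^{1/2}.
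\]
\end{enumerate}

Let $\Delta=1-\sum X_i^2$, where $X_i$ runs over an orthonormal basis of the Lie algebra of $K$. A $K$-type $\kappa$ occurs $O(\dim\kappa)$ times in an irreducible representation. Summing (E) over matrix entries therefore gives an $N_0$ such that, uniformly in irreducible tempered $\rho$,
\begin{equation}\label{e:chh}
\|\Delta^{-N_0}\rho(g)\Delta^{-N_0}\|_1\ll\Xi_G(g).
\end{equation}

\section{Kernels}\label{s:ker}

\begin{definition*}
A \emph{kernel} is a smooth function $(h,x)\mapsto u_h(x)$ on $[0,h_0]\times\g$ that vanishes when $h|x|^2$ exceeds some constant, and whose derivatives in $(h,x)$ of all orders are $O((1+|x|)^{-N})$ for every $N$. Its \emph{symbol} is $\hat u_0$. It is \emph{carried by} a closed set $S\subseteq\g^*$ if each of its Taylor coefficients at $h=0$ has Fourier transform supported in $S$. A set of kernels is \emph{bounded} if $h_0$ and all these constants can be chosen uniformly.
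\end{definition*}

We shrink $h_0$ when convenient. For a unitary representation $\rho$, put
\[
\rho(u)=\int_\g u_h(x)\rho(e^{hx})\,dx .
\]
Fix a real $\theta\in C_c^\infty(\R)$ equal to $1$ near $0$. For $a\in\cS(\g^*)$, the kernel $\theta(h|x|^2)\check a(x)$ has symbol $a$ and is carried by the support of $a$. We denote its operator by $\Op(a)$. This is self-adjoint when $a$ is real.

If the symbol of $u$ vanishes, then $u/h$ is a kernel. This division preserves boundedness and carriers.

\begin{lemma}\label{l:calc}
Let $u,v$ be kernels with symbols $a,b$, and let $y,X\in\g$ and $g\in G$. Each of the following operators is given by a kernel, independent of $\rho$, with the symbol shown.
\[
\begin{array}{ll|ll}
\rho(u)^*&\bar a&\rho(u)\rho(v)&ab\\
\rho(e^{hy})\rho(u)&e^{i\langle y,\xi\rangle}a&h\rho(X)\rho(u)&i\langle X,\xi\rangle a\\
\rho(g)\rho(u)\rho(g)^{-1}&g\cdot a&[\rho(X),\rho(u)]&X\cdot a
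\end{array}
\]
Bounded data give bounded kernels. If $u,v$ are carried by $S$, then so are all these kernels except the conjugate by $g$.
\end{lemma}

\begin{proof}
Put
\[
m_h(x,y)=h^{-1}\log(e^{hx}e^{hy})=\int_0^1Dm_1(thx,thy)(x,y)\,dt .
\]
While $hx$ and $hy$ stay in a small ball, this is smooth up to $h=0$, its derivatives grow at most polynomially in $(x,y)$, and $|m_h(x,y)|\ll|x|+|y|$. Its Taylor coefficients at $h=0$ are polynomials, and $m_0(x,y)=x+y$.

The operators $\rho(e^{hy})\rho(u)$ and $\rho(u)\rho(v)$ are given by
\[
(L_yu)_h(z)=u_h(m_h(-y,z))\,|\det\partial_zm_h(-y,z)|
\quad\text{and}\quad
\int u_h(y)(L_yv)_h(z)\,dy .
\]
The bounds just listed show that these are kernels, and setting $h=0$ gives their symbols. Their Taylor coefficients arise from those of $u$ and $v$ by differentiation, multiplication by polynomials, translation and Euclidean convolution. None of these operations enlarges the support of a Fourier transform.

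Differentiating $L_yu$ at $y=0$ handles $h\rho(X)\rho(u)$. The remaining kernels are $\overline{u_h(-x)}$, $u_h(\Ad(g^{-1})x)$, and the derivative of the latter at $g=1$.
\end{proof}

\begin{lemma}\label{l:trace}
Let $\rho$ vary over the irreducible tempered representations, and let $\pi$ be a fixed one.
\begin{enumerate}[(i)]
\item Suppose that $v_h\to v_0$ in $\cS(\g)$, with $v_h$ supported in $|x|\ll h^{-1/2}$. Then, uniformly in $\rho$,
\[
h^{d_G}\tr\int v_h(x)\rho(e^{hx})\,dx=\int_{h\cO_\rho}\hat v_0\,d\omega+o(1).
\]
\item If a kernel $u$ is carried by $S$, then $\tr\rho(u)=O(h^\infty)$, uniformly over $\rho$ with $h\cO_\rho\cap S=\emptyset$.
\item There is a constant $M$ such that, for $u$ in any bounded set of kernels and $g\in G$,
\[
\|\pi(u)\|_1\ll h^{-d_G},\qquad \tr(\pi(g)\pi(u))\ll h^{-M}\Xi_G(g).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (C) and homogeneity, the left side in (i) is the integral over $h\cO_\rho$ of the Fourier transform of $v_h(x)j(hx)^{-1/2}$. By (B), these integrals form an equicontinuous family of tempered distributions. This gives (i). For (ii), expand $u_h(x)j(hx)^{-1/2}$ in powers of $h$. Only the Taylor remainder contributes.

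For (iii), the subrepresentation theorem \cite[Ch.~VIII]{Kn} embeds the $K$-types of $\pi$ in the sections of a vector bundle on the real flag manifold. This has dimension at most $d_G$. By Weyl's law on it, $\tr\pi(1+h^2\Delta)^{-N}\ll h^{-d_G}$ for large $N$. By Lemma~\ref{l:calc}, $(1+h^2\Delta)^N\pi(u)$ is given by a kernel, so it has bounded operator norm. The first estimate follows. Likewise $\Delta^{N_0}\pi(u)\Delta^{N_0}$ has norm $O(h^{-4N_0})$, and \eqref{e:chh} gives the second.
\end{proof}

\part{Stable elements and relative characters}

Let $k$ be $\R$ or $\C$. Let $k_1$ be either $k$ (the orthogonal case) or a quadratic \'etale $k$-algebra (the unitary case). Let $V=V_H\oplus k_1e$ be an orthogonal sum of nondegenerate hermitian spaces over $k_1$, with $\dim V_H=n$. Let $G\supset H$ be the special orthogonal or unitary groups of $V\supset V_H$, and $\pr:\g^*\to\hh^*$ the restriction map. Write $d=d_G$. Counting roots gives
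\begin{equation}\label{e:dim}
\dim H=d+d_H .
\end{equation}
We fix an irreducible tempered representation $\pi$ of $G$, with limit orbit $\cO$.

\section{Stable elements}\label{s:stab}

An element of $\g^*$ is \emph{stable} if, under the complexification of $H$, its orbit is closed and its stabilizer is finite. This is an open condition. In particular, no limit point of a stable orbit is fixed by a nontrivial one-parameter subgroup.

\subsection{Linear algebra}

\begin{lemma}\label{l:lin}
Let $\xi\in\g^*$ be stable.
\begin{enumerate}[(i)]
\item The stabilizer of $\xi$ in $H$ is trivial, the map $\pr:G\cdot\xi\to\hh^*$ is a submersion at $\xi$, and $\pr\xi$ is regular.
\item If $[\xi_j]\to[\xi]$ and $[\pr\xi_j]\to[\pr\xi]$, then $s_j\xi_j\to\xi$ for some $s_j\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace form identifies $\xi$ with a skew-adjoint operator
\[
x=\begin{pmatrix}A&w\\-w^*&c\end{pmatrix},
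\qquad A=\pr\xi,\quad w\in V_H,\quad w^*=\frac{\langle\,\cdot\,,w\rangle}{\langle e,e\rangle}.
\]
Let $W$ be the span of the vectors $w_i=A^iw$, and $W^\perp$ its orthogonal in $V_H$. \emph{We claim that $W^\perp$ is zero or, in the orthogonal case only, an anisotropic line.}

Otherwise, after extending scalars to $\C$, the operator $A$ has an isotropic eigenvector $v\in W^\perp$. In the unitary case, take $v$ in one of the two isotypic parts for $k_1$, which are totally isotropic. In the orthogonal case, take $v$ in the radical of $W^\perp$ if this is nonzero, and otherwise use a Borel subalgebra of $\mathfrak{so}(W^\perp)$ containing $A$. Then $x$ preserves the line $\C v$. Let $\gamma$ be the cocharacter of $H$ that scales $v$ by $t$ and a dual isotropic vector by $t^{-1}$. The limit of $\Ad(\gamma(t))x$ as $t\to0$ exists and is fixed by $\gamma$. This contradicts stability, and proves the claim.

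Put $m=\dim W$, so that $w_0,\dots,w_{m-1}$ is a basis of $W$.

(i) An element of $H$ fixing $x$ fixes $W$ pointwise. It is therefore trivial, since it has determinant $1$ in the orthogonal case. The annihilator in $\hh$ of $\pr(\g\cdot\xi)$ is the Lie algebra of this stabilizer, so $\pr$ is a submersion.

In the unitary case $A$ has a cyclic vector, so it is regular. In the orthogonal case, its centralizer in $\mathfrak{so}(W)$ consists of the odd polynomials in $A$, and has dimension $\lfloor m/2\rfloor$. If $m=n-1$, then $\mathfrak{so}(V_H)=\mathfrak{so}(W)\oplus W$, and the second summand adds $\dim\ker A|_W=m\bmod 2$. The total is always the rank $\lfloor n/2\rfloor$.

(ii) Attach $x_j,A_j,c_j,w_{i,j}$ to $\xi_j$ in the same way. The identity
\[
\frac{\det(t-x)}{\det(t-A)}=t-c+w^*(t-A)^{-1}w
\]
shows that $c_j\to c$ and that $\langle w_{i,j},w_{l,j}\rangle\to\langle w_i,w_l\rangle$ for all $i,l$. Define $B_j:W\to V_H$ by $B_jw_i=w_{i,j}$ for $i<m$. Then $B_j^*B_j\to1$. The map $B_j(B_j^*B_j)^{-1/2}$ is isometric, and extends by Witt's theorem to an isometry $t_j$ of $V_H$.

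Replace $x_j$ by $t_j^{-1}x_jt_j$. Now $w_{i,j}$ lies in $W$ and tends to $w_i$, for $i<m$. By the convergence of inner products, the $W$-component of $w_{m,j}$ tends to $w_m$, and the form evaluated on its $W^\perp$-component tends to $0$. Hence $w_{m,j}\to w_m$, and $A_j\to A$ on $W$. In the orthogonal case a skew operator is determined by its restriction to a hyperplane. So $x_j\to x$ in all cases.

It remains to arrange that $\det t_j=1$ in the orthogonal case. If $W^\perp\ne0$, the reflection along it fixes $x$ and corrects the sign. If $W^\perp=0$, then $A$ and $x$ both have cyclic vectors, so their kernels have dimension at most $1$. The one that acts in even dimension therefore has nonzero Pfaffian. The corresponding Pfaffians for $\xi_j$ converge to it both before and after conjugation by $t_j$. Hence $\det t_j=1$ for large $j$.
\end{proof}

\subsection{Directions for integration by parts}
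For $s\in H$ put $r(s)=\min(1,\operatorname{dist}(s,1))$, using a left-invariant Riemannian metric.

\begin{lemma}\label{l:move}
Each stable $\xi_0$ has a neighbourhood $B$ with the following property. For every $s\in H-\{1\}$ there is an $X\in\g$ such that, with $Y=X-\Ad(s^{-1})X$ and uniformly in $s$,
\[
|X|\ll1/r(s),\qquad |Y|\ll1,\qquad \langle Y,\xi\rangle\ge\tfrac12\quad(\xi\in B).
\]
\end{lemma}

\begin{proof}
It suffices to obtain the first two bounds together with $\langle Y,\xi_0\rangle=1$. Note that $\langle Y,\xi_0\rangle=\langle X,\xi_0-s\xi_0\rangle$. For $s$ in a compact set we have $|\xi_0-s\xi_0|\gg r(s)$, because the stabilizer is trivial, and also $\|1-\Ad(s^{-1})\|\ll r(s)$. So a suitable $X$ exists there.

It remains to show that every sequence $s_j\to\infty$ has a subsequence on which the bounds hold. Use the Cartan decomposition to write $s_j=\exp(t_jZ_j)k_j$, with $|Z_j|=1$ and $t_j\to+\infty$. We may assume that $Z_j\to Z$. The operators $\ad Z_j$ on $\g$ are symmetric for a fixed inner product.

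There is an eigenvector $X$ of $\ad Z$ with positive eigenvalue $2\delta$ and with $\langle X,\xi_0\rangle=1$. Indeed, otherwise $\exp(-tZ)\xi_0$ would converge as $t\to+\infty$ to a point fixed by $\exp(\R Z)$. Let $X_j$ be the projection of $X$ to the eigenspaces of $\ad Z_j$ with eigenvalue greater than $\delta$. Then $X_j\to X$ and $\Ad(s_j^{-1})X_j\to0$. So $X_j$ works, after scaling by a factor tending to $1$.
\end{proof}

\subsection{Orbit-distinction}
Let $\cO_\st$ be the set of stable points of $\cO$, and put
\[
\Omega=\pr(\cO_\st)\subseteq\hh^*,\qquad\Lambda=[\Omega]\subseteq[\hh^*].
\]
An irreducible tempered representation $\sigma$ of $H$ is \emph{orbit-distinguished} if $\cO_\sigma$ meets $\pr(\cO_\pi)$. For $C\subseteq\Lambda$, let
\[
\cG_h(C)=\{\sigma\text{ tempered}:\ h\lambda_\sigma\in C,\ \ h\cO_\sigma\cap\Omega\ne\emptyset\}.
\]

\begin{lemma}\label{l:omega}
\begin{enumerate}[(i)]
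\item The sets $\Omega$ and $\Lambda$ are open, and $\Omega\to\Lambda$ is a submersion. Each fibre $\Omega_\mu$ is a single regular $H$-orbit.
\item Let $C\subset\Lambda$ be compact and $h$ small. A tempered $\sigma$ with $h\lambda_\sigma\in C$ is orbit-distinguished if and only if it lies in $\cG_h(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (i) follows from Lemma~\ref{l:lin}(i) and (A). If $\xi,\xi'\in\cO_\st$ lie over the same $\mu$, then conjugates of $\pr\xi'$ converge to $\pr\xi$, by Lemma~\ref{l:lin}(ii). By (A), the two are conjugate.

For (ii), let $\xi\in\cO_\st$. By (A), a neighbourhood of $\xi$ is a product whose slices are fibres of $[\,\cdot\,]$, each contained in one $G$-orbit. By (D), $h\cO_\pi$ meets this neighbourhood for small $h$, so it contains the slice over $h\lambda_\pi$. Now $\pr$ is submersive on the slice through $\xi$. By the implicit function theorem, a fixed neighbourhood of $\pr\xi$ lies in both $\Omega$ and $\pr(h\cO_\pi)$ for all small $h$.

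If (ii) fails, there are $h_j\to0$ and points $\eta_j$ lying in exactly one of $\Omega$ and $\pr(h_j\cO_\pi)$, with $[\eta_j]\to\mu\in C$. Write $\eta_j=\pr\xi_j$ with $\xi_j$ in $\cO$ or $h_j\cO_\pi$, so that $[\xi_j]\to[0]$. Choose $\xi\in\cO_\st$ over $\mu$. By Lemma~\ref{l:lin}(ii), conjugates of $\eta_j$ tend to $\pr\xi$. This contradicts the previous paragraph.
\end{proof}

For $b\in C_c^\infty(\Omega)$, define $k_b\in C_c^\infty(\Lambda)$ by $k_b(\mu)=\int_{\Omega_\mu}b\,d\omega$. By (i),
\begin{equation}\label{e:kb}
\int_{h\cO_\sigma}b\,d\omega=k_b(h\lambda_\sigma)\qquad(\sigma\in\cG_h(\Lambda)).
\end{equation}

Let $\g^*_{\mathrm{rs}}$ be the open set of regular stable elements. It contains $\cO_\st$ as a closed submanifold, which $\pr$ maps submersively onto $\Omega$. So there is a surjection
\[
C_c^\infty(\g^*_{\mathrm{rs}})\to C_c^\infty(\Omega),\qquad a\mapsto a^\flat,
\]
where $a^\flat(\eta)\,d\eta$ is the pushforward of the measure $a\,d\omega$ on $\cO$.

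\section{Asymptotics of relative characters}\label{s:rel}

Let $T$ be an operator on $\pi$ that stays bounded when composed on both sides with elements of the enveloping algebra. Put $\phi_T(s)=\tr(\pi(s^{-1})T)$ for $s\in H$. For irreducible tempered $\sigma$, the \emph{relative character} is
\begin{equation}\label{e:H}
\cH_\sigma(T)=\tr\sigma(\phi_T)=\sum_w\int_H\phi_T(s)\langle\sigma(s)w,w\rangle\,ds .
\end{equation}
Here $w$ runs over an orthonormal basis of $\sigma$ that is isotypic for a maximal compact subgroup. By \eqref{e:chh} for $H$, we have, uniformly in $\sigma$,
\begin{equation}\label{e:tempered}
\tr\sigma(\phi)\ll\int_H|\Delta^{N_0}*\phi*\Delta^{N_0}|\;\Xi_H .
\end{equation}
By \eqref{e:chh} for $G$, all derivatives of $\phi_T$ are $O(\Xi_G)$. So \eqref{e:H} converges, and is continuous in $T$, thanks to the estimate
\begin{equation}\label{e:XiXi}
\int_H\Xi_G\,\Xi_H<\infty
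\end{equation}
(see the proofs of \cite[Proposition 1.1]{II} and \cite[\S2]{Har}).

\begin{lemma}\label{l:decay}
Let $S\subset\g^*_{\mathrm{rs}}$ be compact, and let $u$ range over a bounded set of kernels carried by $S$. For every $N\ge0$ and all $s\in H-\{1\}$,
\[
\tr(\pi(s)\pi(u))\ll\Bigl(\frac h{r(s)}\Bigr)^N\min\bigl(h^{-d},\,h^{-M}\Xi_G(s)\bigr).
\]
\end{lemma}

\begin{proof}
The case $N=0$ is Lemma~\ref{l:trace}(iii). We argue by induction.

Cover $S$ by finitely many neighbourhoods $B_l$ from Lemma~\ref{l:move}. With a fixed partition of unity, write the symbol of $u$ as $\sum a_l$, where $a_l$ is supported in $B_l\cap S$. Given $s$, take $X_l,Y_l$ from that lemma, and put
\[
T_l=\Op\Bigl(\frac{a_l}{i\langle Y_l,\,\cdot\,\rangle}\Bigr).
\]
The kernels of the $T_l$ are carried by $S$ and are bounded uniformly in $s$. Since $\sum h\pi(Y_l)T_l$ has the same symbol as $\pi(u)$,
\[
\pi(u)=h\sum_l\pi(Y_l)T_l+h\,\pi(u'),
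\]
where $u'$ lies in a bounded set of kernels carried by $S$.

Identity \eqref{e:ibp} holds because $\pi(X)\pi(s)=\pi(s)\pi(\Ad(s^{-1})X)$ and the trace is cyclic. It gives
\[
\tr(\pi(s)\pi(u))=\frac h{r(s)}\,
\tr\Bigl(\pi(s)\Bigl(\sum_l[\pi(r(s)X_l),T_l]+r(s)\pi(u')\Bigr)\Bigr).
\]
The elements $r(s)X_l$ are bounded. By Lemma~\ref{l:calc}, the inner operator therefore comes from a bounded set of kernels carried by $S$, and the inductive hypothesis applies.
\end{proof}

\begin{theorem}\label{t:rel}
Let $u$ be a kernel with symbol $a$, carried by a compact set $S\subset\g^*_{\mathrm{rs}}$. Uniformly in irreducible tempered $\sigma$,
\[
\cH_\sigma(\pi(u))=\int_{h\cO_\sigma}a^\flat\,d\omega+o(1).
\]
\end{theorem}

\begin{proof}
Let $\phi=\phi_{\pi(u)}$. Differentiating $\phi$ on either side by $hX$, with $X\in\hh$, replaces $u$ by another kernel carried by $S$. So Lemma~\ref{l:decay} applies to all such derivatives.

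Split $\phi=\phi_0+\phi_1$, where $\phi_0$ is supported near $1$ and $\phi_0(e^{hy})=\theta(h|y|^2)\phi(e^{hy})$. On the support of $\phi_1$ we have $r(s)\gg h^{1/2}$, so every derivative of $\phi_1$ is $O(h^\infty\Xi_G)$. By \eqref{e:tempered} and \eqref{e:XiXi}, $\tr\sigma(\phi_1)=O(h^\infty)$.

By \eqref{e:dim},
\[
\sigma(\phi_0)=h^{d_H}\int_\hh v_h(y)\sigma(e^{hy})\,dy,
\qquad v_h(y)=\theta(h|y|^2)\,j(hy)\,h^d\phi(e^{hy}).
\]
Here $r(e^{hy})\asymp h|y|$, so Lemma~\ref{l:decay} shows that $v_h$ is bounded in $\cS(\hh)$. For fixed $y$, Lemmas~\ref{l:calc} and~\ref{l:trace}(i) together with (D) give
\[
v_h(y)\to v_0(y):=\int_\cO a(\xi)e^{-i\langle y,\xi\rangle}\,d\omega(\xi).
\]
Bounded sets in $\cS(\hh)$ are precompact, so $v_h\to v_0$ in $\cS(\hh)$. Since $\hat v_0=a^\flat$, we conclude by applying Lemma~\ref{l:trace}(i) to $\sigma$.
\end{proof}

\part{The average of the period}

\section{The global setting}\label{s:setting}

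\subsection{Groups and representations}
Let $(\GG,\HH)$ be as in the introduction, attached to spaces $V\supset V_H$ over a number field $F$ with adele ring $\A$. The quotients $[\GG]=\GG(F)\backslash\GG(\A)$ and $[\HH]$ are compact. We give them Tamagawa measure, of volumes $\tau(\GG)=\tau(\HH)=2$.

Fix a finite set $R$ of places, containing the archimedean ones, outside which $G_{\mathfrak p}$ and $H_{\mathfrak p}$ have hyperspecial subgroups $K_{\mathfrak p}\supset J_{\mathfrak p}$. Factor the measures so that $K^R=\prod K_{\mathfrak p}$ and $J^R=\prod J_{\mathfrak p}$ have volume $1$. Fix an archimedean place $\mathfrak q$. Write $G=G_{\mathfrak q}$ and $H=H_{\mathfrak q}$, and let $G',H'$ be the products over $R-\{\mathfrak q\}$.

We fix an irreducible $\Pi\subset L^2([\GG])$ with nonzero $K^R$-fixed space $\pi\otimes\pi'$, a representation of $G\times G'$. We assume:
\begin{itemize}
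\item $\pi$ and $\pi'$ are tempered;
\item $G$ is quasi-split and $\pi$ is generic;
\item $G_{\mathfrak p}$ is compact at the archimedean places $\mathfrak p\ne\mathfrak q$.
\end{itemize}
The letter $\Sigma$ runs over those summands in a fixed irreducible decomposition of $L^2([\HH])$ that have a nonzero $J^R$-fixed space $\sigma\otimes\sigma'$.

If $\HH$ is a form of $\SO_2$, then $\GG=B^\times/F^\times$ and $\HH=E^\times/F^\times$, for a quadratic field $E$ in a quaternion algebra $B$. Let $\chi_E$ be the quadratic character of $E/F$ composed with the reduced norm. We call $\Pi$ \emph{exceptional} if we are in this case and $\Pi\otimes\chi_E\cong\Pi$.

\subsection{Branching coefficients}
The spaces $\Hom_{H_{\mathfrak p}}(\pi_{\mathfrak p},\sigma_{\mathfrak p})$ have dimension at most one \cite{AGRS,Wa,SZ}. For $\mathfrak p\in R-\{\mathfrak q\}$ and tempered $\sigma_{\mathfrak p}$, define $\cH_{\sigma_{\mathfrak p}}$ by \eqref{e:H}. Then $\cH_{\sigma_{\mathfrak p}}(v\otimes\bar v)=\|\ell v\|^2$, where $\ell$ spans this space \cite{SV,Wa,BP}. For non-tempered unitary $\sigma_{\mathfrak p}$, define $\cH_{\sigma_{\mathfrak p}}$ by this last formula, with any spanning $\ell$. Let $\cH_{\sigma'}$ be the product of these forms.

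If $\sigma$ is tempered and $\cH_\sigma\ne0$, multiplicity one gives a number $\LL$ such that, for smooth $v\in\pi$ and $v'\in\pi'$,
\begin{equation}\label{e:L}
\bigl\|\text{projection to $\Sigma$ of }(v\otimes v')|_{[\HH]}\bigr\|^2
=\LL\,\cH_\sigma(v\otimes\bar v)\,\cH_{\sigma'}(v'\otimes\overline{v'}).
\end{equation}
We take $\LL=0$ if $\cH_{\sigma'}=0$.

\subsection{Admissible sets}
On the unitary dual of $H'$, and likewise on that of each factor, consider two spaces of functions:
\[
\cE_1=\{\sigma'\mapsto\cH_{\sigma'}(T')\},\qquad
\cE_2=\{\sigma'\mapsto\tr\sigma'(\phi)\}.
\]
Here $T'$ runs over the smooth finite-rank tensors in $\pi'\otimes\overline{\pi'}$. The function $\phi$ runs over the Hecke algebra, whose elements we take to be finite under the compact archimedean factors.

The integrals of these functions against Plancherel measure are $\tr T'$ and $\phi(1)$. The second statement is the Plancherel formula. The first follows by applying that formula to truncations of $\phi_{T'}$. Dominated convergence applies, by the $p$-adic forms of (E) and \eqref{e:XiXi}, because the representations of a given level have finite Plancherel measure.

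Call a function $w$ \emph{approximable} if, for $i=1,2$ and each $\eps>0$, there are $f,f_+\in\cE_i$ with
\begin{equation}\label{e:approx}
|w-f|\le f_+\ \text{ on the whole unitary dual},\qquad\int f_+\le\eps .
\end{equation}

At a finite place, the tempered $\sigma_{\mathfrak p}$ with $\cH_{\sigma_{\mathfrak p}}\ne0$ form a disjoint union of compact \emph{components} \cite{Wa,MW,BP}. A component consists of the unitary unramified twists of a square-integrable representation of a Levi subgroup, up to conjugacy. Each twist stands for the unique distinguished summand of its induced representation. Plancherel measure on a component is finite, absolutely continuous and of full support. At an archimedean place $\mathfrak p\ne\mathfrak q$, the components are points.

A component is \emph{allowable} if every continuous function on it, extended by zero, is approximable. The definition in \cite[\S24]{NV} also imposes positivity on the test data, so ours is less restrictive. Archimedean components are allowable by Schur orthogonality; see Lemma~\ref{l:cusp} for examples at finite places.

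\begin{definition*}
A set $U\subset\Lambda$ is \emph{admissible} if it is nonempty, open and precompact in $\Lambda$, with boundary of measure zero. A set $U'$ of representations of $H'$ is \emph{admissible} if it is a nonempty open subset, with boundary of measure zero, of a finite union of products of allowable components.
\end{definition*}

For such sets, put
\[
\cF_h=\{\Sigma:\ \sigma\text{ tempered and orbit-distinguished},\ h\lambda_\sigma\in U,\ \sigma'\in U'\}.
\]

\section{Equidistribution}\label{s:equi}

Fix a smooth $v'\in\pi'$. The rule
\[
[v_1\otimes\overline{v_2}]=(v_1\otimes v')\,\overline{(v_2\otimes v')}
\]
extends to a $G$-equivariant, positivity-preserving map $T\mapsto[T]$ from trace class operators on $\pi$ to $L^1([\GG])$. It satisfies $\|[T]\|_{L^1}\le\|v'\|^2\|T\|_1$ and $\int[T]=\|v'\|^2\tr T$.

All the functions $[T]$ descend to one compact manifold $\mathcal X$, the quotient of $[\GG]$ by an open compact subgroup of the finite adelic points. It is a finite union of spaces $\Gamma\backslash G_\infty$, with $G_\infty=\GG(F\otimes\R)$ and $\Gamma\subset\GG(F)$.

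\begin{theorem}\label{t:equi}
Suppose that $\Pi$ is not exceptional. For a kernel $u$ with symbol $a\in C_c^\infty(\g^*)$,
\[
h^d\int_{[\HH]}[\pi(u)]\to\frac{\tau(\HH)}{\tau(\GG)}\,\|v'\|^2\int_\cO a\,d\omega .
\]
The left side is bounded on bounded sets of kernels.
\end{theorem}

Let $G^+\subset G$ be the connected subgroup with Lie algebra $[\g,\g]$. It is normal in $\GG(\A)$.

\begin{lemma}\label{l:ratner}
A finite measure on $\mathcal X$ that is invariant under the centralizer in $G$ of a regular nilpotent element $x\in\g$ is invariant under $G^+$.
\end{lemma}

\begin{proof}
Let $\mathfrak u$ be the centralizer of $x$ in $[\g,\g]$. By (A), $\exp\mathfrak u$ is a unipotent group. It suffices to treat an ergodic $\exp\mathfrak u$-invariant probability measure on $\Gamma\backslash G_\infty$. Ratner's theorem \cite{Ra} says that this is the invariant measure on a closed orbit of a closed subgroup $L\supseteq\exp\mathfrak u$. After conjugating $x$ and $L$, we may assume that $\Gamma\cap L$ is a lattice in $L$.

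Let $\mathbf M$ be the Zariski closure of $\Gamma\cap L$ in $\operatorname{Res}_{F/\Q}\GG$. It is defined over $\Q$, and it normalizes the Lie algebra $\mathfrak l$ of $L$. It is reductive, because $\GG(F)$ has no nontrivial unipotent elements. By Borel's density theorem \cite[4.7.1]{Mo} it contains every unipotent element of $L$, so its Lie algebra contains $x$.

By Jacobson--Morozov, $x$ is the raising element of an $\mathfrak{sl}_2$-triple in that Lie algebra. Let $y$ be the lowering element. The ideal $[\g,\g]$ is a module for this triple, so it is spanned by the spaces $(\ad y)^i\mathfrak u$. These all lie in $\mathfrak l$. Hence $L\supseteq G^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:equi}]
\emph{Passing to a limit.} Differentiating $[\pi(u)]$ along $X\in\g$ replaces $\pi(u)$ by its commutator with $\pi(X)$. Differentiating at another archimedean place only affects the copies of $v'$. By Lemmas~\ref{l:calc} and~\ref{l:trace}(iii), all derivatives of $h^d[\pi(u)]$ are therefore bounded in $L^1$. By Sobolev's inequality, $h^d[\pi(u)]$ is bounded in $C^1(\mathcal X)$, uniformly over bounded sets of kernels.

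The space $\cS(\g^*)$ is separable. By Arzel\`a--Ascoli, any sequence $h\to0$ thus has a subsequence along which $h^d[\Op(a)]$ converges uniformly for every $a$. Call the limit $[a]$. Any kernel $u$ with symbol $a$ gives the same limit, since $\pi(u)-\Op(a)=h\pi(u')$ for a kernel $u'$.

By Lemma~\ref{l:calc}, the map $a\mapsto[a]$ is $G$-equivariant, and $[a^2]\ge0$ for real $a$. Squares are dense in the nonnegative elements of $C_c^\infty(\g^*)$, so the map is positive. By Lemma~\ref{l:trace}(i) and (D),
\begin{equation}\label{e:mass}
\int_{[\GG]}[a]=\|v'\|^2\int_\cO a\,d\omega .
\end{equation}
It remains to show that $[a]$ has the same mean on $[\HH]$ as on $[\GG]$.

\emph{Invariance.} Let $f\in C(\mathcal X)$. By positivity and \eqref{e:mass},
\[
\int_{[\GG]}[a]\,f=\int_\cO a\,D_f\,d\omega
\]
for some $D_f\in L^\infty(\cO)$. The map $f\mapsto D_f$ is bounded, positive and $G$-equivariant. So $G$ moves $D_f$ continuously in norm, and $D_f$ is a continuous function on each of the finitely many orbits in $\cO$.

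For $\xi\in\cO$, the functional $f\mapsto D_f(\xi)$ is then a finite measure invariant under the stabilizer of $\xi$. By Lemma~\ref{l:ratner} it is $G^+$-invariant. Hence $[a]$ is $G^+$-invariant.

Let $\widetilde\GG$ be the simply connected cover of the derived group of $\GG$. Since $G$ is quasi-split, each $F$-simple factor of $\widetilde\GG$ is noncompact at $\mathfrak q$. By strong approximation \cite[Theorem 7.12]{PR}, $\widetilde\GG(F)\widetilde\GG(F_{\mathfrak q})$ is dense in $\widetilde\GG(\A)$. The image of $\widetilde\GG(F_{\mathfrak q})$ is $G^+$, so $[a]$ is invariant under $\widetilde\GG(\A)$. The image of the latter contains all commutators. Thus $[a]$ is a function on a compact abelian quotient of $\GG(\A)$.

\emph{Characters.} The mean of $[a]$ on $[\HH]$ is therefore the sum of its Fourier coefficients at the characters $\chi$ of $\GG(\A)$ that are trivial on $\GG(F)$, $\widetilde\GG(\A)$ and $\HH(\A)$.
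\begin{itemize}
\item In the unitary case, $\det\HH(\A)=\det\GG(\A)$, so $\chi=1$.
\item In the orthogonal case with $n\ge3$, the space $V_H$ is isotropic at almost all $\mathfrak p$. There the spinor norm is surjective on $H_{\mathfrak p}$, so $\chi_{\mathfrak p}=1$. The rational variety $\GG$ satisfies weak approximation, so $\chi=1$.
\item In the orthogonal case with $n=2$, $\chi$ is the reduced norm followed by an idele class character trivial on the norms from $E$. So $\chi$ is $1$ or $\chi_E$. As $\Pi$ is not exceptional, $\Pi\chi_E$ is orthogonal to $\Pi$, and the coefficient at $\chi_E$ vanishes.\qedhere
\end{itemize}
\end{proof}

\section{Truncating the spectrum}\label{s:trunc}

\begin{lemma}\label{l:trunc}
Let $v_h$ be smooth vectors in a unitary representation of $H$ that is a direct sum of irreducibles, and let $v_{h,\sigma}$ be their isotypic components. Suppose that, for some nonnegative $b\in C_c^\infty(\Omega)$,
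\begin{equation}\label{e:conv}
\langle e^{hy}v_h,v_h\rangle\to\int b(\eta)e^{i\langle y,\eta\rangle}d\eta
\qquad\text{in }C^\infty(\hh).
\end{equation}
Then $\sum_{\sigma\notin\cG_h(C)}\|v_{h,\sigma}\|^2\to0$ for some compact $C\subset\Lambda$.
\end{lemma}

\begin{proof}
\emph{Tempered $\sigma$.} Choose a real $c\in C_c^\infty(\Omega)$ equal to $1$ on the support of $b$. Let $C$ be the image in $\Lambda$ of the support of $c$. By dominated convergence, the operator of a kernel on $\hh$ with symbol $a$ has expectation tending to $\int ab$ in $v_h$. Hence
\[
\|v_h-\Op(c)v_h\|^2\to\int(1-c)^2b=0 .
\]
If $\sigma\notin\cG_h(C)$ is tempered, then $h\cO_\sigma$ misses the support of $c$. By Lemma~\ref{l:trace}(ii), the trace of $\Op(c)^2$ on $\sigma$ is $O(h^\infty)$. So $\Op(c)$ has norm at most $1/2$ on all such $\sigma$ once $h$ is small. Their total mass is then at most $4\|v_h-\Op(c)v_h\|^2$.

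\emph{Non-tempered $\sigma$.} We first recall why $\lambda_\sigma$ lies within $O(1)$ of a root hyperplane. The representation $\sigma$ is the Langlands quotient attached to a proper parabolic subgroup $MAN$, a tempered representation $\delta$ of $M$, and a parameter $\nu$ with strictly dominant real part. Unitarity bounds $\operatorname{Re}\nu$ \cite[IV.5]{BW}. It also gives a Weyl element $w$ normalizing $A$, with $w\delta\cong\delta$ and $w\nu=-\bar\nu$ \cite[Theorem 16.6]{Kn}. Let $\lambda_0$ be the infinitesimal character of $\delta\otimes e^{i\operatorname{Im}\nu}$. Then $w$ fixes $\lambda_0$ modulo the complex Weyl group of $M$, and does not belong to that group. So $\lambda_0$ is singular, while $\lambda_\sigma=\lambda_0+\operatorname{Re}\nu$.

Let $\mu_h$ be the measure on $[\hh^*]$ with mass $\|v_{h,\sigma}\|^2$ at $h\lambda_\sigma$, for each $\sigma$. For a homogeneous invariant $p$ of degree $m$, differentiating \eqref{e:conv} at $y=0$ gives
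\[
\int p\,d\mu_h=h^m\langle z_pv_h,v_h\rangle\to\int p(\eta)b(\eta)\,d\eta .
\]
Thus all moments of $\mu_h$ converge to those of the pushforward $\mu$ of $b\,d\eta$. Since $\mu$ has compact support, the $\mu_h$ are tight and converge weakly to $\mu$. The singular locus is closed and $\mu$-null. Within any bounded set, the points $h\lambda_\sigma$ with $\sigma$ non-tempered approach this locus uniformly. So their total mass tends to $0$.
\end{proof}

\section{The weighted formulas}\label{s:weighted}

\begin{theorem}\label{t:weighted}
Suppose that $\Pi$ is not exceptional, and let $U$ be admissible. For small $h$, the number $\LL$ is defined and nonnegative whenever $\sigma\in\cG_h(U)$. There is a constant $\nu(U)>0$ such that
\begin{align}
h^d\sum_{\Sigma:\,\sigma\in\cG_h(U)}\LL\,f(\sigma')
&\to\frac{\tau(\HH)}{\tau(\GG)}\,\nu(U)\int f &&(f\in\cE_1),\label{e:w1}\\
h^d\sum_{\Sigma:\,\sigma\in\cG_h(U)}f(\sigma')
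&\to\tau(\HH)\,\nu(U)\int f &&(f\in\cE_2).\label{e:w2}
\end{align}
\end{theorem}

\begin{proof}
By polarization we may assume that $f$ comes from $T'=v'\otimes\overline{v'}$ in \eqref{e:w1}, and from $\phi=\phi_1*\phi_1^*$ in \eqref{e:w2}. In either case, write the assertion as $h^d\sum m(\Sigma)\to\kappa\,\nu(U)$.

We shall construct, for suitable $b$, vectors $v_h$ that satisfy \eqref{e:conv} with $\kappa b$ in place of $b$. Their components will satisfy
\begin{equation}\label{e:comp}
\|v_{h,\Sigma}\|^2=h^d\,m(\Sigma)\bigl(k_b(h\lambda_\sigma)+o(1)\bigr),
\end{equation}
uniformly for $\sigma\in\cG_h(C)$, for each compact $C\subset\Lambda$.

\emph{The period.} Let $a\in C_c^\infty(\g^*_{\mathrm{rs}})$ be real, and put $b=(a^2)^\flat$. By Theorem~\ref{t:rel} and \eqref{e:kb},
\[
\cH_\sigma(\Op(a)^2)=k_b(h\lambda_\sigma)+o(1)\qquad(\sigma\in\cG_h(\Lambda)).
\]
Choosing $a$ with $k_b\ge2$ on $C$ shows that $\LL$ is defined and nonnegative on $\cG_h(C)$ for small $h$. For general $a$, take an orthonormal basis $(e_i)$ of $\pi$ and put
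\[
v_h=h^{d/2}\bigl((\Op(a)e_i\otimes v')|_{[\HH]}\bigr)_i\in L^2([\HH])\otimes\ell^2 .
\]
All Sobolev norms of the vectors $\Op(a)e_i$ are square-summable. So $v_h$ is smooth, and
\[
\langle e^{hy}v_h,v_h\rangle=h^d\int_{[\HH]}[\pi(e^{hy})\Op(a)^2].
\]
By Lemma~\ref{l:calc} and Theorem~\ref{t:equi}, this converges pointwise to $\kappa\int b(\eta)e^{i\langle y,\eta\rangle}d\eta$, and its derivatives in $y$ are locally bounded. This gives \eqref{e:conv}. Summing \eqref{e:L} over $i$ gives \eqref{e:comp}.

\emph{The count.} Let $c\in C_c^\infty(\Omega)$ be real, and put $b=c^2$. Let
\[
v_h=h^{(\dim H)/2}\,\Op(c)\otimes\phi_1 ,
\]
viewed as a Hilbert--Schmidt operator on the $J^R$-fixed part of $L^2([\HH])$. The group $H$ acts on such operators by left multiplication. Lemma~\ref{l:trace}(i), \eqref{e:dim} and \eqref{e:kb} give \eqref{e:comp}.

The matrix coefficient $\langle e^{hy}v_h,v_h\rangle$ is a trace on the compact quotient $[\HH]$. The support of the test function is fixed away from $\mathfrak q$, and shrinks to $\{1\}$ at $\mathfrak q$. So, for bounded $y$ and small $h$, only the identity contributes to the trace formula. If $u$ is the kernel of $\Op(c)^2$, we get
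\[
\langle e^{hy}v_h,v_h\rangle=\tau(\HH)\,\phi(1)\,(L_yu)_h(0)\to\kappa\,\check b(-y)
\qquad\text{in }C^\infty(\hh).
\]
This is \eqref{e:conv}.

\emph{Conclusion, in both cases.} Given $C$, take $b$ with $k_b\ge2$ on $C$. As $\|v_h\|$ is bounded, \eqref{e:comp} gives
\[
h^d\sum_{\sigma\in\cG_h(C)}m(\Sigma)\ll1 .
\]
Hence, for any $b$ as above, the errors in \eqref{e:comp} add up to $o(1)$. Since $\|v_h\|^2\to\kappa\int b$, Lemma~\ref{l:trunc} yields
\begin{equation}\label{e:smooth}
h^d\sum_{\sigma\in\cG_h(\Lambda)}m(\Sigma)\,k_b(h\lambda_\sigma)\to\kappa\int b .
\end{equation}
Every real test function $a$ is a difference of squares, because $4a=(a+a_1)^2-(a-a_1)^2$ if $a_1=1$ on the support of $a$. So \eqref{e:smooth} holds for all $b\in C_c^\infty(\Omega)$, in both cases.

For smooth $k$ on $\Lambda$, multiplying $b(\eta)$ by $k([\eta])$ multiplies $k_b$ by $k$. We may therefore choose $b_0\ge0$ with $k_{b_0}=1$ near $\overline U$. Let $\nu$ be the pushforward of $b_0\,d\eta$ to $\Lambda$. It is absolutely continuous, and $\nu(U)>0$. Apply \eqref{e:smooth} to $b=b_0\cdot k([\,\cdot\,])$, with $k$ approximating the indicator function of $U$ from above and from below. As $m(\Sigma)\ge0$ and $\nu(\partial U)=0$, both formulas follow, with the same $\nu(U)$.
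\end{proof}

\section{The normalized formula}

\begin{theorem}\label{t:main}
In the setting of \S\ref{s:setting}, let $U$ and $U'$ be admissible, and suppose that $\Pi$ is not exceptional. Then $|\cF_h|\asymp h^{-d}$ for small $h$, and
\[
\frac1{|\cF_h|}\sum_{\Sigma\in\cF_h}\LL\to\frac1{\tau(\GG)}=\frac12 .
\]
\end{theorem}

\begin{proof}
A tensor product of nonnegative approximable functions is approximable. Indeed, take the functions $f_i$ in \eqref{e:approx} to be real, as we may. Then
\[
|w_1\otimes w_2-f_1\otimes f_2|\le f_{1,+}\otimes(f_2+f_{2,+})+(f_1+2f_{1,+})\otimes f_{2,+},
\]
and the right side has integral $O(\eps)$. By Urysohn and Stone--Weierstrass, the indicator function of $U'$ lies between two linear combinations of products of continuous functions on allowable components, with integrals as close as we like. So it is approximable.

Since $\LL\ge0$, we may therefore take $f$ to be this indicator function in \eqref{e:w1} and \eqref{e:w2}. By Lemma~\ref{l:omega}(ii), both sums then run over $\cF_h$ when $h$ is small. Thus
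\[
h^d\sum_{\Sigma\in\cF_h}\LL\to\frac{\tau(\HH)}{\tau(\GG)}\,\nu(U)\vol(U'),
\qquad h^d|\cF_h|\to\tau(\HH)\,\nu(U)\vol(U')>0 .
\]
Divide the first limit by the second.
\end{proof}

Wherever the Ichino--Ikeda/N.~Harris formula is known or assumed, substituting it for $\LL$ gives the average of central $L$-values stated in \cite[Theorem 31.11]{NV}.

\section{Complements}

Neither of the following results is used above.

\subsection{Allowable components}
The examples of allowable components in \cite{NV} are those \emph{of cuspidal type}, whose inducing data are supercuspidal. With our definition they are quickly verified.

\begin{lemma}\label{l:cusp}
A component $D$ of cuspidal type is allowable.
\end{lemma}

\begin{proof}
Let $M$ be the Levi subgroup. Then $D$ is the set of unitary data in a Bernstein variety $\Theta$. Let $Y\subset\Theta$ be the closure of the set of cuspidal supports of unitary representations. It is compact and is fixed pointwise by hermitian duality. So the regular functions that are real on $Y$ are dense in $C(Y,\R)$. Through the Bernstein centre \cite{Be}, multiplication by them preserves $\cE_1$ and $\cE_2$.

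Let $Z\subset D$ be the closed null set of data fixed by a nontrivial element of $N(M)/M$. Over $D-Z$ the induced representation is irreducible \cite[Theorem 6.6.1]{Ca}. Near a point of $D-Z$, a datum can be conjugate to its hermitian dual only through the trivial element, and is then unitary. So $D-Z$ is open in $Y$.

Each $\cE_i$ contains an $f_0\ge0$ that is supported over $\Theta$, at least $1$ on $D$, and continuous on $D-Z$. For $\cE_2$, take the dimension of the vectors fixed by a small open subgroup. For $\cE_1$, use the compactness of $D$ and the continuity of \eqref{e:H} in the inducing data.

Let $w\in C(D)$ be nonnegative. Then $w/f_0$, extended by zero, is bounded and continuous on $Y-Z$. Choose regular functions with $z_-\le w/f_0\le z_+$ there, and with $z_-\le0$ and $z_+\ge\max w$ on $Z$. As $Z$ is null, we can make $\int(z_+-z_-)f_0$ arbitrarily small. Since $z_-f_0\le w\le z_+f_0$ on the whole unitary dual, $w$ is approximable.
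\end{proof}

\subsection{The exceptional case}\label{s:dihedral}
Let $\Pi$ be exceptional. By multiplicity one for $B^\times$ \cite{JL}, multiplication by $\chi_E$ preserves $\Pi$. It acts on $\pi\otimes\pi'$ as $\bigotimes_{\mathfrak p\in R}I_{\mathfrak p}$, where the involution $I_{\mathfrak p}$ intertwines $\pi_{\mathfrak p}$ with its twist.

Since $\chi_E$ is trivial on $\HH(\A)$, each $I_{\mathfrak p}$ commutes with $H_{\mathfrak p}$. It therefore acts on $\Hom_{H_{\mathfrak p}}(\pi_{\mathfrak p},\sigma_{\mathfrak p})$ by a sign $\epsilon_{\mathfrak p}$. Let $\epsilon(\Sigma)=\epsilon_{\mathfrak q}\epsilon'$ be the product of these signs.

\begin{proposition}
For exceptional $\Pi$ and admissible $U,U'$,
\[
\frac1{|\cF_h|}\sum_{\Sigma\in\cF_h}\LL
=\frac1{|\cF_h|}\sum_{\Sigma\in\cF_h}\frac{1+\epsilon(\Sigma)}2+o(1).
\]
There are examples in which $\LL=0$ for every $\Sigma\in\cF_h$.
\end{proposition}

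\begin{proof}
Formula \eqref{e:w2} did not use Theorem~\ref{t:equi}, so it still holds.

If $E$ splits at $\mathfrak p$, then $I_{\mathfrak p}$ is scalar. Otherwise $H_{\mathfrak p}$ is compact. So $\epsilon'$ is constant on each product of components.

If $I_{\mathfrak q}$ is not scalar, then $(G,H)=(\mathrm{PGL}_2(\R),\SO(2))$. The eigenspaces of $I_{\mathfrak q}$ are then a lowest and a highest weight representation of $\mathrm{SL}_2(\R)$. Their limit orbits are the two half-cones, which lie over the two half-lines that make up $\Lambda$. We may treat these half-lines separately.

In all cases, then, we may take $\epsilon_{\mathfrak q}$ to be constant, and Lemma~\ref{l:trace}(i) gives $h^d\tr(I_{\mathfrak q}\pi(u))\to\epsilon_{\mathfrak q}\int_\cO a\,d\omega$. Now keep the Fourier coefficient at $\chi_E$ in the proof of Theorem~\ref{t:equi}. With $I'=\bigotimes_{\mathfrak p\ne\mathfrak q}I_{\mathfrak p}$, this replaces $\|v'\|^2=\int f$ by
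\[
\|v'\|^2+\epsilon_{\mathfrak q}\langle I'v',v'\rangle=\int(1+\epsilon_{\mathfrak q}\epsilon')f .
\]
The rest of the argument is unchanged, and gives the formula.

For an example, let $B$ be an indefinite quaternion division algebra over $\Q$, and $E\subset B$ a real quadratic field. Choose a unitary Hecke character of $E$ whose restriction to the ideles of $\Q$ is the character of $E/\Q$, and which does not factor through the norm at any prime ramified in $B$. The second condition can be arranged by twisting with a character of $[\HH]$, since $H_p$ is compact at those primes. Let $\Pi$ be the Jacquet--Langlands transfer of its automorphic induction. Then $\Pi$ is exceptional and satisfies the assumptions of \S\ref{s:setting}.

At a prime $p$ ramified in $B$, the character $\chi_E$ is nontrivial on $G_p$. So $I_p$ is not scalar, and both signs $\epsilon_p$ occur. We may therefore take for $U'$ a product of components on which $\epsilon=-1$. It is admissible by Lemma~\ref{l:cusp}, because $\HH$ is a torus. A form and its product with $\chi_E$ have the same restriction to $[\HH]$. So every period in this family equals its own negative, and vanishes.
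\end{proof}

\begin{thebibliography}{AGRS}
\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis and G. Schiffmann. Multiplicity one theorems. \emph{Ann. of Math.} 172, 2010.
\bibitem[AT]{AT} E. Assing and R. Toma. The orbit method in number theory through the sup-norm problem for $\mathrm{GL}(2)$. arXiv:2503.06224.
\bibitem[BV]{BV} D. Barbasch and D. Vogan. The local structure of characters. \emph{J. Funct. Anal.} 37, 1980.
\bibitem[Be]{Be} J. Bernstein. Le ``centre'' de Bernstein. In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}. Hermann, 1984.
\bibitem[BR]{BR} J. Bernstein and A. Reznikov. Subconvexity bounds for triple $L$-functions and representation theory. \emph{Ann. of Math.} 172, 2010.
\bibitem[BP]{BP} R. Beuzart-Plessis. La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires. \emph{M\'em. Soc. Math. Fr.} 149, 2016.
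\bibitem[BW]{BW} A. Borel and N. Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed. AMS, 2000.
\bibitem[CR]{CR} P. Carrillo Rouse. A Schwartz type algebra for the tangent groupoid. arXiv:0802.3596.
\bibitem[Ca]{Ca} W. Casselman. \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}. Notes, 1995.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.} 387, 1988.
\bibitem[DG]{DG} J. Duistermaat and V. Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. \emph{Invent. Math.} 29, 1975.
\bibitem[Ham]{Ham} T. Hammonds. Relative character asymptotics beyond stability for $\mathrm{PGL}_2\times\mathrm{GL}_1$. arXiv:2602.14845.
\bibitem[Har]{Har} R. N. Harris. The refined Gross--Prasad conjecture for unitary groups. \emph{IMRN}, 2014.
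\bibitem[II]{II} A. Ichino and T. Ikeda. On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture. \emph{Geom. Funct. Anal.} 19, 2010.
\bibitem[JL]{JL} H. Jacquet and R. Langlands. \emph{Automorphic forms on $\mathrm{GL}(2)$}. Lecture Notes in Math. 114, 1970.
\bibitem[Kn]{Kn} A. Knapp. \emph{Representation theory of semisimple groups}. Princeton, 1986.
\bibitem[Ko1]{Ko1} B. Kostant. The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group. \emph{Amer. J. Math.} 81, 1959.
\bibitem[Ko2]{Ko2} B. Kostant. Lie group representations on polynomial rings. \emph{Amer. J. Math.} 85, 1963.
\bibitem[Ko3]{Ko3} B. Kostant. On Whittaker vectors and representation theory. \emph{Invent. Math.} 48, 1978.
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger. \emph{Sur les conjectures de Gross et Prasad II}. Ast\'erisque 347, 2012.
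\bibitem[Mo]{Mo} D. W. Morris. \emph{Ratner's theorems on unipotent flows}. Chicago, 2005.
\bibitem[Ne]{Ne} P. D. Nelson. Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$. arXiv:2012.02187.
\bibitem[NV]{NV} P. D. Nelson and A. Venkatesh. The orbit method and analysis of automorphic forms. \emph{Acta Math.} 226, 1--209, 2021. Our comments refer to the text of arXiv:1805.07750.
\bibitem[PR]{PR} V. Platonov and A. Rapinchuk. \emph{Algebraic groups and number theory}. Academic Press, 1994.
\bibitem[RS]{RS} S. Rallis and G. Schiffmann. Multiplicity one conjectures. arXiv:0705.2168.
\bibitem[Ra]{Ra} M. Ratner. On Raghunathan's measure conjecture. \emph{Ann. of Math.} 134, 1991.
\bibitem[Ri]{Ri} M. Rieffel. Lie group convolution algebras as deformation quantizations of linear Poisson structures. \emph{Amer. J. Math.} 112, 1990.
\bibitem[Ro1]{Ro1} W. Rossmann. Kirillov's character formula for reductive Lie groups. \emph{Invent. Math.} 48, 1978.
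\bibitem[Ro2]{Ro2} W. Rossmann. Limit characters of reductive Lie groups. \emph{Invent. Math.} 61, 1980.
\bibitem[Ro3]{Ro3} W. Rossmann. Limit orbits in reductive Lie algebras; Tempered representations and orbits. \emph{Duke Math. J.} 49, 1982.
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh. \emph{Periods and harmonic analysis on spherical varieties}. Ast\'erisque 396, 2017.
\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu. Multiplicity one theorems: the Archimedean case. \emph{Ann. of Math.} 175, 2012.
\bibitem[Va]{Va} V. S. Varadarajan. \emph{Harmonic analysis on real reductive groups}. Lecture Notes in Math. 576, 1977.
\bibitem[Wa]{Wa} J.-L. Waldspurger. Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad, 2e partie; Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann. \emph{Ast\'erisque} 346, 2012.
\bibitem[We]{We} J. Wen. Nonvanishing of central $L$-values for definite $\SO(n+1)\times\SO(n)$ via equidistribution of stabilizer orbits. arXiv:2612.44185.
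\end{thebibliography}
\end{document}
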